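# A short proof of the density conjecture for principal congruence subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the density theorem of Assing, Blomer and Nelson for cusp forms on the principal congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$ of arbitrary level. For $n\ge5$ the argument gives a stronger exponent. It also removes the restriction on the residue characteristic from their non-vanishing theorem for Whittaker functions. The main ingredients are the Iwahori factorization and a bound for the area of a hyperbolic region.

## 1. Introduction

Sarnak's density hypothesis [SX] asserts that strong violations of the Ramanujan conjecture are rare. For principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$ it was proved by Huxley [Hu] when $n=2$, by Assing and Blomer [AB] for squarefree level, and by Assing, Blomer and Nelson [ABN] in general. The last proof rests on the theory of types and on a delicate count of ramified Kloosterman sets. We show that both can be replaced by short direct arguments.

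### 1.1. Statement of the main results

Let $n\ge2$, let $q\in\mathbb N$, and let $v$ be a place of $\mathbb Q$ not dividing $q$. Write $\Gamma(q)\subseteq\mathrm{SL}_n(\mathbb Z)$ for the principal congruence subgroup and put $X(q)=\Gamma(q)\backslash\mathrm{SL}_n(\mathbb R)/\mathrm{SO}_n(\mathbb R)$. We consider cusp forms $\varpi$ on $X(q)$ that are eigenfunctions of the invariant differential operators and, for finite $v$, of the Hecke operators at $v$. Their Langlands parameters $\mu_{\varpi,v}(j)$ are normalized to be imaginary in the tempered case, and $\sigma_{\varpi,v}=\max_j|\Re\mu_{\varpi,v}(j)|$.

For $M\ge1$, let $\mathcal F$ be a maximal orthogonal family of such forms with $\|\mu_{\varpi,\infty}\|\le M$. Let $N_v(\sigma,\mathcal F)$ be the number of $\varpi\in\mathcal F$ with $\sigma_{\varpi,v}\ge\sigma$.

**Theorem 1.1.** *Put $\kappa=\max(n+2,\,2n-2)$. There is a constant $A$, depending only on $n$, such that for all $\sigma\ge0$ and $\epsilon>0$,*
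$$N_v(\sigma,\mathcal F)\ll_{n,v,\epsilon}M^A\,q^{\,n^2-1-2\kappa\sigma+\epsilon}.$$

**Remark 1.2.** Since $[\mathrm{SL}_n(\mathbb Z):\Gamma(q)]\asymp q^{n^2-1}$ and $\kappa\ge n+2$, this contains the main theorem [ABN, Theorem 1.1]:
$$N_v(\sigma,\mathcal F)\ll M^A\,[\mathrm{SL}_n(\mathbb Z):\Gamma(q)]^{1-\frac{2\sigma}{n-1}(1+\frac1{n+1})+\epsilon}.$$
The two bounds agree for $n\le4$, and Theorem 1.1 is stronger for $n\ge5$.

### 1.2. The methods

We keep the strategy of [Bl, AB, ABN], which is to bound a sum of weights $Z^{2\sigma_{\varpi,v}}$ by the geometric side of a Kuznetsov formula. The use of minors to restrict the moduli, and the special role of the Weyl element with blocks $(1,n-2,1)$, also come from those papers. None of their lemmas is used.

On the spectral side, [ABN] reduces to supercuspidal representations and produces regular types, using local character expansions and Hecke algebra isomorphisms. We instead move a non-zero value of a Whittaker function to the identity by a single averaging operator. Working with the Rankin–Selberg integral slightly to the right of $s=1$ then makes a separate bound for $\dim\pi^{K(q)}$ unnecessary.

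On the geometric side, we keep only the conditions on $n-1$ principal minors. For the Weyl elements that occur, each condition restricts one coordinate or one product of two coordinates. These minors underlie the change of variables in [ABN, Lemma 3.4]. The point here is that nothing else is needed, at any place of $\mathbb Q$. We use no cancellation in Kloosterman sums for $n\ge4$, so the bounds of [BM] are not required. For $n\le3$ we use only Weil's bound to prime modulus.

The other external inputs are standard facts about Whittaker models and Rankin–Selberg integrals, which we state where they are used.

### 1.3. Lower bounds for Whittaker functions

Let $F$ be a non-archimedean local field with ring of integers $\mathfrak o$ and maximal ideal $\mathfrak p$. Let $0\ne\mathfrak q\subseteq\mathfrak p$ be an ideal, with principal congruence subgroup $K(\mathfrak q)\subseteq\mathrm{GL}_n(\mathfrak o)$. Let $\psi$ be a character of $F$ that is trivial on $\mathfrak q$ but not on $\mathfrak p^{-1}\mathfrak q$. We extend it to upper unipotent matrices by $\psi(u)=\psi(\sum u_{i,i+1})$.

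**Theorem 1.3.** *Let $\pi$ be a generic irreducible representation of $\mathrm{GL}_n(F)$, realized in its $\psi$-Whittaker model. If $\pi^{K(\mathfrak q)}\ne0$, then $W(1)\ne0$ for some $W\in\pi^{K(\mathfrak q)}$.*

This is proved in [ABN, Theorem 1.6] for residue characteristic $p>2n$, and is stated there as an expectation for all $p$. Our proof is a variant of the computation behind Jacquet's lemma [Ca, §4]. The equivariant vector that we derive from it in §2.1 is a form of the Howe vectors of Rodier and Baruch [Ro, Ba]. A related construction at level $\mathfrak p$ appears in [Gr].

### 1.4. Odds and ends

1. We do not revisit the applications in [ABN], or its separate refinement for $n=3$ (Theorem 1.9 there).
2. Progress on the Ramanujan conjecture itself has been reported very recently; see [R] and the preprints cited there. We have not examined that work. The only pointwise bound used below is $\sigma_{\varpi,v}\le1/2$.

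### 1.5. Notation

Implied constants may depend on $n$, $v$ and $\epsilon$, and $\epsilon$ may change from line to line. The exponent in $M^{O(1)}$ depends only on $n$. The letter $\ell$ denotes a place and $p$ a prime.

Let $G=\mathrm{GL}_n$, with upper unipotent subgroup $U$ and diagonal torus $T$. Let $T'\subset T$ consist of the matrices with last entry $1$. At the real place, $T$ and $T'$ mean matrices with positive entries. The standard row vectors are $e_1,\dots,e_n$.

Put $K_\infty=\mathrm O_n(\mathbb R)$, $K_p=G(\mathbb Z_p)$ and $K=\prod_\ell K_\ell$. Let $K_p(q)$ be the kernel of reduction modulo $q\mathbb Z_p$. The group $K(q)=K_\infty\prod_pK_p(q)$ is normal in $K$.

We use Lebesgue measure on $\mathbb R$, and give $\mathbb Z_p$, $T(\mathbb Z_p)$, $T'(\mathbb Z_p)$ and $K_\ell$ volume one. Unipotent groups carry product measures. With $\delta(a)=\prod_{i<j}|a_i/a_j|$, Haar measure on $G$ is $\delta(a)^{-1}du\,da\,dk$ for $g=uak$. We write $[G]=\mathbb R_{>0}G(\mathbb Q)\backslash G(\mathbb A)$ and $[U]=U(\mathbb Q)\backslash U(\mathbb A)$.

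With $\psi_0$ the standard character of $\mathbb Q\backslash\mathbb A$, put
$$\psi(u)=\psi_0\Big(\frac{u_{1,2}+\dots+u_{n-1,n}}q\Big),\qquad D=\operatorname{diag}(q^{n-1},\dots,q,1)\in T(\mathbb R).$$
The matrix $D$ is placed at the real place only. For $b\in T(\mathbb A)$ define the submultiplicative height
$$\|b\|=\prod_\ell\|b\|_\ell,\qquad\|b\|_\ell=\prod_{i=1}^n\max(|b_i|_\ell,|b_i|_\ell^{-1}).$$

Let $\mathcal A$ be the set of cuspidal representations $\pi\subset L^2([G])$ with $\pi^{K(q)}\ne0$ and $\|\mu_{\pi,\infty}\|\le M$. At an unramified place the parameters satisfy $\{\mu_j\}=\{-\bar\mu_j\}$ and $|\Re\mu_j|\le1/2$ [JS, LRS]. Our basic quantity is
$$B_\pi(b)=\delta(b)^{-1}\sum_{\phi\in\mathrm{ONB}(\pi^{K(q)})}|W_\phi(b)|^2,\qquad W_\phi(g)=\int_{[U]}\phi(ug)\overline{\psi(u)}\,du.$$

Finally, fix a smooth bi-$K_\infty$-invariant function $f_0\ge0$ on $G(\mathbb R)/\mathbb R_{>0}$ with integral one, supported within distance $c/M$ of $K_\infty$. We choose it so that $f_0$ and its first derivatives are $\ll M^{O(1)}$. It acts on the spherical vector with parameter $\mu$ by the scalar
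$$\hat f_0(\mu)=\int f_0(x)\,\delta(a(x))^{1/2}a(x)^\mu\,dx,$$
where $a(x)$ is the Iwasawa component of $x$, scaled to have determinant one. If $c$ is small in terms of $n$, then $|\hat f_0(\mu)|\ge1/2$ for $\|\mu\|\le M$.

## 2. The spectral estimate

This section bounds the weighted dimension of $\pi^{K(q)}$ by an average of $B_\pi$.

**Proposition 2.1.** *There is a number $1\le L\ll M^{O(1)}$, independent of $q$, such that for all $\pi\in\mathcal A$ and $Z\ge1$,*
$$Z^{2\sigma_{\pi,v}}\dim\pi^{K(q)}\ll M^{O(1)}q^{n(n-1)/2}(qZ)^\epsilon\int_{\substack{a\in T'(\mathbb R)\\ \|a\|\le L}}\int_{\substack{t\in T(\mathbb Q_v)\\ \|t\|\le2Z}}B_\pi(Dat)\,dt\,da.$$

By uniqueness of Whittaker models, $B_\pi(Db)$ is a constant multiple of $\prod_\ell B_\ell(b_\ell)$, with the following local factors.

- At a prime, $B_p(a)=\delta(a)^{-1}\sum_W|W(a)|^2$, summed over an orthonormal basis of $\pi_p^{K_p(q)}$ in the $\psi$-Whittaker model. For $p\nmid q$ we normalize $B_p(1)=1$.
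- At infinity, $B_\infty(a)=\delta(a)^{-1}|W_\mu(a)|^2$. Here $W_\mu$ is the spherical Whittaker function for the character $\psi_0(\sum u_{i,i+1})$; translation by $D$ has removed the denominator $q$.

Fix $s=1+2\epsilon$ with $0<\epsilon\le1/4$. The proposition reduces to three local statements.

**Lemma 2.2.** *For $p\mid q$ we have $\int_{T'(\mathbb Q_p)}B_p(a)|\det a|^s\,da\ll B_p(1)$, uniformly in $p$, $q$ and $\pi$.*

**Lemma 2.3.** *There is $1\le L\ll M^{O(1)}$, depending only on $n,\epsilon,M$, such that*
$$\int_{T'(\mathbb R)}B_\infty(a)(\det a)^s\,da\le2L^2\int_{\substack{a\in T'(\mathbb R)\\ \|a\|\le L}}B_\infty(a)\,da.$$

**Lemma 2.4.** *Let $b\in T(\mathbb R)$ if $v=\infty$, and let $b=1$ if $v$ is finite. For $Z\ge1$,*
$$Z^{2\sigma_{\pi,v}}B_v(b)\ll M^{O(1)}Z^\epsilon\int_{\substack{t\in T(\mathbb Q_v)\\ \|t\|\le2Z}}B_v(bt)\,dt.$$

*Proof of Proposition 2.1, assuming the lemmas.* Put $H(g)=|\det g|\prod_\ell\|e_ng\|_\ell^{-n}$, using the Euclidean norm at infinity and the maximum norm elsewhere. Let $E(g)=\sum_\gamma H(\gamma g)^s$, where $\gamma$ runs over $G(\mathbb Q)$ modulo the standard parabolic subgroup of type $(n-1,1)$. Minkowski's theorem on short lattice vectors gives $E(g)\gg1$ for all $g$.

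The Rankin–Selberg unfolding [JS, §4] states that, for a cusp form $\phi\in\pi$,
$$\int_{[G]}|\phi|^2E\,dg=c_n\int_{\mathbb A^\times U(\mathbb A)\backslash G(\mathbb A)}|W_\phi|^2H^s\,dg,$$
with $c_n$ depending only on $n$. Sum this over an orthonormal basis of $\pi^{K(q)}$. The function $\sum_\phi|W_\phi|^2$ is right $K$-invariant, because $K(q)$ is normal in $K$. Hence
$$\dim\pi^{K(q)}\ll q^{sn(n-1)/2}\int_{T'(\mathbb A)}B_\pi(Da)|\det a|^s\,da.\tag{2.1}$$

For $p\nmid q$, the local factor of this integral is $(1-p^{-ns})L_p(s,\pi\times\tilde\pi)$ [JS, §2]. The function $L(s,\pi\times\tilde\pi)$ has non-negative Dirichlet coefficients. By Li's theorem it is $\ll C(\pi)^\epsilon$ at our fixed $s>1$, where $C(\pi)$ is the analytic conductor ([Li, Theorem 2]; see [HT, §3] for this form). Since $\pi^{K(q)}\neq0$, the arithmetic conductor of $\pi$ divides $q^n$ [MY]. So the primes $p\nmid q$ contribute $O((qM)^\epsilon)$.

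By Lemma 2.2, the primes $p\mid q$ contribute $O(q^\epsilon)\prod_{p\mid q}B_p(1)$. Thus
$$\dim\pi^{K(q)}\ll q^{n(n-1)/2}(qM)^\epsilon\int_{T'(\mathbb R)}B_\pi(Da)(\det a)^s\,da.$$
Now apply Lemma 2.3 and then Lemma 2.4. ∎

### 2.1. The ramified places

We use the notation of §1.3, with $\pi$ a local representation, and put $V=\pi^{K(\mathfrak q)}$. If $W\in V$ and $a\in T(F)$, right invariance under the simple root subgroups of $K(\mathfrak q)$ gives $W(a)=\psi(xa_i/a_{i+1})W(a)$ for all $x\in\mathfrak q$. Therefore
$$W(a)\ne0\quad\Longrightarrow\quad|a_1|\le|a_2|\le\dots\le|a_n|.\tag{2.2}$$

*Proof of Theorem 1.3.* The space $V$ is stable under $\mathrm{GL}_n(\mathfrak o)$. By the Iwasawa decomposition, there are $W\in V$ and $a\in T(F)$ with $W(a)\ne0$.

Every $k\in K(\mathfrak q)$ factors inside $K(\mathfrak q)$ as $k=u\bar b$, with $u$ upper unipotent and $\bar b$ lower triangular. We have $\psi(u)=1$, and (2.2) shows that $a^{-1}\bar ba\in K(\mathfrak q)$. Thus $W(ka)=W(a)$. The average
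$$W'(g)=\frac1{\operatorname{vol}K(\mathfrak q)}\int_{K(\mathfrak q)}W(gka)\,dk$$
lies in $V$ and satisfies $W'(1)=W(a)\ne0$. ∎

*Proof of Lemma 2.2.* Take $F=\mathbb Q_p$ and $\mathfrak q=q\mathbb Z_p$. Embed $G_r=\mathrm{GL}_r(F)$ in the upper left corner and put $U_r=U\cap G_r$. By Bernstein's theorem [Be], the invariant norm on the Whittaker model of a generic irreducible unitary representation is, up to a scalar,
$$\|W\|^2=\int_{U_{n-1}\backslash G_{n-1}}|W(h)|^2\,dh.$$
Note that $\delta(a)B_p(a)=\max_{0\ne W\in V}|W(a)|^2/\|W\|^2$.

Put $J=K(\mathfrak q)\cap G_{n-1}$ and $\nu=\operatorname{vol}(U_{n-1}\backslash U_{n-1}J)$. For $a\in T'(F)$ and $W\in V$, the function $|W|$ is constant on $U_{n-1}\backslash U_{n-1}aJ$. This set has volume $\nu|\det a|/\delta(a)$, so
$$B_p(a)|\det a|\le\nu^{-1}.\tag{2.3}$$

We claim that equality holds at $a=1$. With $W'$ as above, put
$$W_0(g)=\int_{U(\mathfrak o)}W'(gu)\overline{\psi(u)}\,du.$$
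Then $W_0\in V$, $W_0(1)=W'(1)\ne0$, and $W_0(gu)=\psi(u)W_0(g)$ for $u\in U(\mathfrak o)$.

Suppose $W_0(h)\ne0$ with $h\in G_r$ and $1\le r\le n-1$. Taking $u=\left(\begin{smallmatrix}I_r&x\\0&1\end{smallmatrix}\right)\in G_{r+1}$ gives $\psi(e_rhx)=\psi(e_rx)$ for all $x\in\mathfrak o^r$. Hence $e_rh\equiv e_r\pmod{\mathfrak q}$, and so $h\in U_rh'(J\cap G_r)$ for some $h'\in G_{r-1}$ with $W_0(h')\ne0$. By induction, $W_0|_{G_{n-1}}$ is supported on $U_{n-1}J$. Therefore $\|W_0\|^2=\nu|W_0(1)|^2$, which proves the claim.

Combining (2.2), (2.3) and $B_p(1)=\nu^{-1}$, we obtain
$$\int_{T'(F)}B_p(a)|\det a|^s\,da\le B_p(1)\prod_{j=1}^{n-1}\big(1-p^{-j(s-1)}\big)^{-1}\ll B_p(1).\qquad∎$$

### 2.2. The real place

*Proof of Lemma 2.3.* Stade's formula [St, Theorem 1.1] states that, for $z>1$,
$$I(z):=\int_{T'(\mathbb R)}B_\infty(a)(\det a)^z\,da=\frac{c_\mu}{\Gamma_{\mathbb R}(nz)}\prod_{i,j}\Gamma_{\mathbb R}(z+\mu_i+\bar\mu_j).$$
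Here $\Gamma_{\mathbb R}(z)=\pi^{-z/2}\Gamma(z/2)$, and $c_\mu$ does not depend on $z$. Stirling's formula gives $I(1+\epsilon)\ll I(s)$, uniformly in $\mu$. So for some $c=c(n,\epsilon)>0$, the region $\det a\le c$ contributes at most $c^\epsilon I(1+\epsilon)\le I(s)/4$ to $I(s)$.

Next consider the norm
$$\|F\|_s^2=\int_{\mathbb R^\times U(\mathbb R)\backslash G(\mathbb R)}|F|^2H^s\,dg,$$
for which $\|W_\mu\|_s^2\asymp I(s)$. Right translations by elements of a fixed compact set are uniformly bounded in this norm. Let $R(E_{ij})$ denote right differentiation by an elementary matrix. We have
$$W_\mu(g)=\hat f_0(\mu)^{-1}\int W_\mu(gx)f_0(x)\,dx.$$
Moving the derivative onto $f_0$ gives $\|R(E_{ij})W_\mu\|_s\ll M^{O(1)}\|W_\mu\|_s$.

The function $\sum_{i,j}|R(E_{ij})W_\mu|^2$ is right $K_\infty$-invariant, and
$$|R(E_{i,i+1})W_\mu(a)|=2\pi(a_i/a_{i+1})|W_\mu(a)|.$$
It follows that
$$\int_{T'(\mathbb R)}\sum_i(a_i/a_{i+1})^2B_\infty(a)(\det a)^s\,da\ll M^{O(1)}I(s).$$
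So, for a suitable $Y\ll M^{O(1)}$, the region $\max_ia_i/a_{i+1}\ge Y$ also contributes at most $I(s)/4$.

Outside these two regions we have $\|a\|\le L$ for some $L\ll M^{O(1)}$, and hence $(\det a)^s\le L^2$. ∎

### 2.3. Detecting non-tempered parameters

*Proof of Lemma 2.4.* Write $\sigma=\sigma_{\pi,v}$, and order the parameters at $v$ so that $\Re\mu_1=-\sigma$.

For $v=p$ we argue as in [Bl]. Shintani's formula [Sh] gives
$$B_p(\operatorname{diag}(p^k,1,\dots,1))=|\lambda_k|^2,\qquad\sum_{k\ge0}\lambda_kx^k=\prod_j(1-p^{-\mu_j}x)^{-1}.$$
Multiply the series by $\prod_{j\ge2}(1-p^{-\mu_j}x)$ and compare coefficients. This gives $p^{2k\sigma}\ll\sum_{j\le k}|\lambda_j|^2$. Now take $p^k\le Z<p^{k+1}$.

For $v=\infty$ we imitate this, using a matrix beta integral of Gindikin's type (cf. [FK, Chapter VII]). For a symmetric matrix $Y$, let $\det(Y)_+$ be $\det Y$ if $Y$ is positive definite, and $0$ otherwise. For $\alpha>0$, integration over the upper triangular matrices $x$ with a given diagonal yields
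$$\int\det(1-xx^\top)_+^\alpha\prod_{i<j}dx_{ij}=c_{n,\alpha}\prod_j(1-x_{jj}^2)_+^{\alpha+(n-1)/2},\qquad c_{n,\alpha}>0.\tag{2.4}$$
To see this, write $x=\left(\begin{smallmatrix}x'&y\\0&r\end{smallmatrix}\right)$ and $Y=1-x'x'^\top$. Then
$$\det(1-xx^\top)_+=\det(Y)_+\,(1-r^2-y^\top Y^{-1}y)_+.$$
The $y$-integral in (2.4) is therefore a constant times $\det(Y)_+^{\alpha+1/2}(1-r^2)_+^{\alpha+(n-1)/2}$, and (2.4) follows by induction.

For $\omega\in C_c^\infty(\mathbb R_{>0})$, define the compactly supported bi-$K_\infty$-invariant function
$$h(x)=\det(1-xx^\top)_+^{(n+1)/2}\,|\det x|^{(n-1)/2}\,\omega(|\det x|).$$
By (2.4),
$$\delta(t)^{-1/2}\int_{U(\mathbb R)}h(ut)\,du=c\,\omega(\det t)\prod_j(1-t_j^2)_+^n.\tag{2.5}$$
The same identity holds with $|h|$ and $|\omega|$.

The eigenvalue $\hat h(\mu)$ of $h$ on the spherical vector is the integral of (2.5) against $t^\mu$. Put $\hat\omega(z)=\int\omega(y)y^{-z}\,dy/y$. We have
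$$\int_0^1(1-t^2)^nt^{z-1}\,dt=\frac{2^nn!}{\prod_{i=0}^n(z+2i)},$$
so Mellin inversion gives
$$\hat h(\mu)=\frac{c'}{2\pi i}\int_{\Re z=1}\frac{\hat\omega(z)}{Q(z)}\,dz,\qquad Q(z)=\prod_{j=1}^n\prod_{i=0}^n(z+\mu_j+2i),$$
where $c'>0$ depends only on $n$.

Fix a smooth function $\omega_0$ supported in $[1/2,1]$ with $\int\omega_0(y)\,dy/y=1$. Let $Q_1(z)=Q(z)/(z+\mu_1)$, and choose
$$\omega(y)=Q_1\Big(y\frac d{dy}\Big)\big[y^{-\mu_1}\omega_0(Zy)\big].$$
Then $\hat\omega(z)/Q(z)=Z^w\hat\omega_0(w)/w$ with $w=z+\mu_1$, so $\hat h(\mu)=c'$. Moreover, $\omega$ is supported in $[1/(2Z),1/Z]$ and satisfies $\omega\ll M^{O(1)}Z^{-\sigma}$.

Now take absolute values in $\hat h(\mu)W_\mu(b)=\int W_\mu(bx)h(x)\,dx$ and apply (2.5) to $|h|$. On the support of (2.5) we have $\|t\|=1/\det t\le2Z$. Therefore
$$Z^\sigma B_\infty(b)^{1/2}\ll M^{O(1)}\int_{\|t\|\le2Z}B_\infty(bt)^{1/2}\,dt.$$
The region of integration has volume $O((\log2Z)^n)$, so the Cauchy–Schwarz inequality finishes the proof. ∎

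## 3. Properties of Kloosterman integrals

In this section and the next, $q\ge3$ and $b\in T(\mathbb A)$ satisfies
$$b_p=1\ \text{ for }p\mid q,\qquad\|b\|\le c_0q^\kappa,\tag{3.1}$$
where $0<c_0\le1$ is sufficiently small in terms of $n$. We put
$$\beta=Db,\qquad d=\prod_p\|b\|_p\in\mathbb N,\qquad X=q^{\kappa-n}.$$

Let $f=\prod_\ell f_\ell$, where
$$f_\infty=f_0*f_0^*,\qquad f_p=[K_p:K_p(q)]\,1_{K_p(q)},$$
and $f_0^*(x)=f_0(x^{-1})$. The function $f_\infty$ is $\ll M^{O(1)}$. It is supported in $\mathbb R_{>0}C_\infty$, where $C_\infty=C_\infty^{-1}$ is a fixed compact set of matrices of determinant $\pm1$. Put $C_p=K_p(q)$.

Call $\xi\in G(\mathbb Q)$ *relevant* if it is block antidiagonal with scalar blocks. For such $\xi$ let $U_\xi=U\cap\xi^{-1}U^\top\xi$, and define
$$\mathcal O(\xi)=\int_{U(\mathbb A)}\int_{U_\xi(\mathbb A)}f(\beta^{-1}u_1\xi u_2\beta)\,\psi(u_1u_2)\,du_2\,du_1=\prod_\ell\mathcal O_\ell(\xi).$$

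Let $\Lambda_j(g)$ and $\Delta_j(g)$ denote the lower left and lower right $j\times j$ minors of $g$. The first is bi-$U$-invariant. The second is invariant under left multiplication by $U$ and under conjugation by $T$.

**Lemma 3.1.** *Suppose $\mathcal O(\xi)\ne0$. Then $\det\xi=\pm1$, and the numbers*
$$m_j=d\,\Lambda_j(\xi)/q^{\min(j,n-j)}\qquad(1\le j\le n-1)$$
*are integers with $|m_1|,|m_{n-1}|\le X$. Either $\xi=\pm1$, or $\xi$ has one of the forms*
$$\begin{pmatrix}0&t_1I_{n-1}\\t_2&0\end{pmatrix},\qquad\begin{pmatrix}0&t_1\\t_2I_{n-1}&0\end{pmatrix},\qquad\begin{pmatrix}0&0&t_1\\0&t_2I_{n-2}&0\\t_3&0&0\end{pmatrix},\tag{3.2}$$
*the third only for $n\ge3$. The pair $(m_1,m_{n-1})$ determines $\xi$ up to $O(1)$ possibilities.*

*Proof.* Let $g=u_1\xi u_2$ be a point where the integrand is non-zero. Then $\det\xi$ is a unit at every prime, so $\det\xi=\pm1$. Consequently $g_\ell\in\beta_\ell C_\ell\beta_\ell^{-1}$ for every $\ell$.

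We estimate $\Lambda_j(\xi)=\Lambda_j(g)$ place by place.

- For $p\mid q$, the first $\min(j,n-j)$ columns of the lower left $j\times j$ block of $g_p$ are divisible by $q$.
- For $p\nmid q$, we have $|\Lambda_j(\xi)|_p\le\|b\|_p$.
- At infinity, $|\Lambda_j(\xi)|\ll\|b\|_\infty\,q^{-j(n-j)}$.

Hence $m_j\in\mathbb Z$ and
$$m_j\ll\|b\|\,q^{-j(n-j)-\min(j,n-j)}.$$
The exponent of $q$ is $-n$ for $j\in\{1,n-1\}$. For $2\le j\le n-2$, a range that requires $n\ge4$, it is at most $-(2n-2)=-\kappa$. By (3.1), we get $|m_1|,|m_{n-1}|\le X$ and $m_j=0$ for $2\le j\le n-2$.

For relevant $\xi$, we have $\Lambda_j(\xi)\ne0$ exactly when the last $j$ rows form a union of blocks. This leaves only the stated shapes. In each of them, $\Lambda_1(\xi)$, $\Lambda_{n-1}(\xi)$ and $\det\xi=\pm1$ determine the $t_i$ up to sign. ∎

The next bound uses no cancellation from $\psi$.

**Lemma 3.2.** *We have $\mathcal O(\pm1)\ll M^{O(1)}\delta(\beta)q^{n(n+1)/2}$. For $\xi$ as in (3.2),*
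$$\mathcal O(\xi)\ll M^{O(1)}\delta(\beta)\,q^{n(n+1)/2}\cdot q^{1-n+\epsilon}.$$

*Proof.* We may assume $\mathcal O(\xi)\ne0$. For fixed $u_2$, the $u_1$-integral at $\ell$ is supported in a translate of $\beta_\ell(U\cap C_\ell C_\ell^{-1})\beta_\ell^{-1}$. Hence
$$|\mathcal O_\ell(\xi)|\le\sup f_\ell\cdot\delta(\beta_\ell)\operatorname{vol}(U\cap C_\ell C_\ell^{-1})\cdot\operatorname{vol}(S_\ell),\tag{3.3}$$
where
$$S_\ell=\{u\in U_\xi(\mathbb Q_\ell):\xi u\in U(\mathbb Q_\ell)\,\beta_\ell C_\ell\beta_\ell^{-1}\}.$$
The product over $\ell$ of the factors other than $\operatorname{vol}(S_\ell)$ is $\ll M^{O(1)}\delta(\beta)q^{n^2-n(n-1)/2}$. This settles $\xi=\pm1$, for which $U_\xi$ is trivial.

Put $\mathcal D_p=1+q\mathbb Z_p$, and let $\mathcal D_\infty$ be a sufficiently large fixed interval. By the invariance of $\Delta_j$, every $u\in S_\ell$ satisfies
$$\Delta_j(\xi u)\in\mathcal D_\ell\qquad(1\le j\le n-1).\tag{3.4}$$
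We will deduce that
$$\operatorname{vol}(S_\ell)\le\lambda_\ell\operatorname{vol}(\mathcal D_\ell)^{n-1}|c_1\cdots c_{n-1}|_\ell^{-1},\tag{3.5}$$
where the $c_j\in\mathbb Q^\times$ depend only on $\xi$, each $\lambda_\ell\ge1$, and $\prod_\ell\lambda_\ell\ll q^\epsilon$. Since $\prod_\ell\operatorname{vol}(\mathcal D_\ell)\ll1/q$, the lemma then follows from the product formula.

For the first matrix in (3.2), the coordinates of $U_\xi$ are the entries of the first row, and $\Delta_j(\xi u)=\pm t_1^{j-1}t_2\,u_{1,n-j+1}$. For the second, they are the entries of the last column, and $\Delta_j(\xi u)=\pm t_2^{j}\,u_{n-j,n}$. In both cases (3.4) gives (3.5) with $\lambda_\ell=1$.

For the third matrix, write
$$u=\begin{pmatrix}1&x&z\\0&I_{n-2}&y\\0&0&1\end{pmatrix},$$
with the entries of $x$ and $y$ indexed by $2,\dots,n-1$. Then
$$\Delta_j(\xi u)=c_j\Big(z-\sum_{i>n-j}x_iy_i\Big),\qquad c_j=t_3t_2^{j-1}.$$
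So (3.4) first confines $z$, and then successively $x_{n-1}y_{n-1},\dots,x_2y_2$, to sets of volume $\rho_j=\operatorname{vol}(\mathcal D_\ell)/|c_j|_\ell$ for $j=1,\dots,n-1$.

We also need crude bounds for $x$ and $y$. The entries of matrices in $\beta_\ell C_\ell\beta_\ell^{-1}$, and of their inverses, are bounded by $L_p=|d|_p^{-1}$ at a prime and by $L_\infty\ll q^{O(1)}$ at infinity. For $g=u_1\xi u$, the last row of $g$ is $t_3(1,x,z)$, and the first column of $g^{-1}$ is $t_1^{-1}(xy-z,-y^\top,1)^\top$. Thus, on $S_\ell$,
$$|x_i|_\ell\le R_1:=L_\ell/|t_3|_\ell,\qquad|y_i|_\ell\le R_2:=L_\ell|t_1|_\ell.$$

At a prime, the pairs $(x_i,y_i)$ in this box whose product lies in a given set of volume $\rho_j$ have measure at most
$$\int_{|x|_p\le R_1}\min\Big(R_2,\frac{\rho_j}{|x|_p}\Big)dx\le\rho_j\Big(1+\log_p^+\frac{R_1R_2}{\rho_j}\Big).$$
At infinity the same bound holds up to an absolute constant, with the natural logarithm.

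It remains to control the logarithms. We have
$$\frac{R_1R_2}{\rho_j}=\frac{L_\ell^2\,|t_1t_2^{j-1}|_\ell}{\operatorname{vol}(\mathcal D_\ell)},\qquad t_1=\pm\frac d{qm_{n-1}},\qquad t_2^{n-2}=\pm\frac{m_{n-1}}{m_1}.$$
The first quantity is $\ll q^{O(1)}$ at infinity. At a prime it is at most $|N|_p^{-1}$, where $N=d^2q^2|m_1m_{n-1}|\ll q^{O(1)}$. So (3.5) holds with
$$\lambda_p=(1+v_p(N))^{n-2},\qquad\lambda_\infty\ll(\log q)^{n-2}.$$
The divisor bound gives $\prod_\ell\lambda_\ell\ll q^\epsilon$. ∎

In small rank we need an additional saving.

**Lemma 3.3.** *Let $\xi$ be antidiagonal with $\mathcal O(\xi)\neq0$. Put $m=|m_1|$ if $n=2$, and $m=|m_1m_2|$ if $n=3$. In these two cases, the bound of Lemma 3.2 may be multiplied by*
$$\theta(m)=\prod_{p\,\|\,m,\ p\,\nmid\,dq}2p^{-1/2}.$$

*Proof.* Let $p$ occur in this product. The bound for $\mathcal O_p(\xi)$ supplied by (3.3) and (3.5) is at least $|m|_p^{-1}=p$. So it suffices to show that $|\mathcal O_p(\xi)|\le2\sqrt p$. Here $\beta_p\in K_p$ and $U_\xi=U$, and the integrand is $1_{K_p}(u_1\xi u_2)\psi(u_1u_2)$.

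For $n=2$ we have $v_p(t_2)=1=-v_p(t_1)$ and
$$\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}0&t_1\\t_2&0\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}=\begin{pmatrix}t_2x&t_1+t_2xy\\t_2&t_2y\end{pmatrix}.$$
Therefore
$$\mathcal O_p(\xi)=\sum_{\substack{x',y'\bmod p\\x'y'\equiv-t_1t_2}}\psi_{0,p}\Big(\frac{x'+y'}{qt_2}\Big).$$
This is a classical Kloosterman sum modulo $p$ with unit parameters, and Weil's bound $2\sqrt p$ applies [We].

For $n=3$, one of $\Lambda_1(\xi)$ and $\Lambda_2(\xi)$ is a unit at $p$, and the other has valuation one. Inverting $\xi$ interchanges them up to sign and conjugates the local integral. So we may assume that $t_3$ is a unit and $v_p(t_2)=1=-v_p(t_1)$.

Write $u_1=n_1\operatorname{diag}(u',1)$ and $u_2=\operatorname{diag}(1,u'')n_2$. Here $n_1$ differs from the identity only in its last column, and $n_2$ only in its first row. Then
$$u_1\xi u_2=n_1\begin{pmatrix}0&u'\xi'u''\\t_3&0\end{pmatrix}n_2,\qquad\xi'=\begin{pmatrix}0&t_1\\t_2&0\end{pmatrix}.$$
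The first column and last row show that this matrix lies in $K_p$ exactly when $n_1,n_2$ are integral and $u'\xi'u''\in\mathrm{GL}_2(\mathbb Z_p)$. Thus $\mathcal O_p(\xi)$ equals the integral just computed for $n=2$. ∎

## 4. The geometric estimate

We now sum the bounds of the previous section. Only an upper bound for the cuspidal spectrum is needed, so Bessel's inequality takes the place of the full Kuznetsov formula.

**Proposition 4.1.** *For $q\ge3$ and $b$ satisfying (3.1),*
$$\sum_{\pi\in\mathcal A}B_\pi(Db)\ll M^{O(1)}q^{n(n+1)/2+\epsilon}.$$

*Proof.* Let $f_1=f_0\prod_pf_p$, so that $f=f_1*f_1^*$. The Poincaré series
$$P(g)=\int_{[U]}\sum_{\gamma\in G(\mathbb Q)}f_1(\beta^{-1}u^{-1}\gamma g)\,\overline{\psi(u)}\,du$$
is continuous and compactly supported on $[G]$. For $\phi\in\pi^{K(q)}$, unfolding gives $\int_{[G]}\phi P=\hat f_0(\mu_{\pi,\infty})W_\phi(\beta)$. By Bessel's inequality and a second unfolding,
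$$\frac{\delta(\beta)}4\sum_{\pi\in\mathcal A}B_\pi(\beta)\le\|P\|^2=\int_{[U]}\int_{[U]}\sum_{\gamma\in G(\mathbb Q)}f(\beta^{-1}u_1^{-1}\gamma u_2\beta)\,\psi(u_1^{-1}u_2)\,du_1\,du_2.$$

Split the sum into Bruhat double cosets $U(\mathbb Q)\xi U(\mathbb Q)$ with $\xi$ monomial, and unfold each one. The term of $\xi$ vanishes unless $\psi(\xi u\xi^{-1})=\psi(u)$ on the adelic points of $U\cap\xi^{-1}U\xi$.

Let $\xi_i$ be the non-zero entry in row $i$ of $\xi$, lying in column $w(i)$. If $w(i+1)>w(i)$, apply this condition to the root subgroup in position $(w(i),w(i+1))$. It gives $w(i+1)=w(i)+1$ and $\xi_{i+1}=\xi_i$. So only relevant $\xi$ survive, and each surviving term equals $\mathcal O(\xi)$.

By Lemma 3.2, the terms $\xi=\pm1$ are acceptable. It remains to show that the number of non-scalar $\xi$ with $\mathcal O(\xi)\ne0$ is $O(q^{n-1+\epsilon})$, where each $\xi$ covered by Lemma 3.3 is counted with weight $\theta(m)$.

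For $n\ge3$, Lemma 3.1 shows that the first two forms in (3.2) account for $O(X)$ elements. This suffices because $X\le q^{n-1}$.

For $n\ge4$, consider the third form and write $t_2=r_1/r_2$ in lowest terms. Then $m_1=kr_2^{n-2}$ and $m_{n-1}=\pm kr_1^{n-2}$ for a non-zero integer $k$. The number of possibilities is
$$\ll\sum_{k\le X}(X/k)^{2/(n-2)}\ll X\log X\ll q^{n-2+\epsilon}.$$

Finally, let $n\in\{2,3\}$ and let $\xi$ be antidiagonal. Now $X=q^2$, so $m\le Y:=q^{2(n-1)}$. Each $m$ arises from $O(\tau(m))$ elements $\xi$, where $\tau$ is the divisor function. Rankin's trick gives
$$\sum_{m\le Y}\tau(m)\theta(m)\le Y^{1/2+\epsilon}\prod_{p\nmid dq}\big(1+O(p^{-1-\epsilon})\big)\prod_{p\mid dq}O(1)\ll q^{n-1+\epsilon}.\qquad∎$$

## 5. The endgame

We prove Theorem 1.1. We may assume $\sigma\le1/2$, since otherwise there is nothing to count. Let $L$ be as in Proposition 2.1.

First we enlarge the level. Choose $r\in\{3,5\}$ different from $v$, and multiply $q$ by the least power of $r$ that is at least $2L/c_0$. The members of $\mathcal F$ remain orthogonal cusp forms with the same parameters at the new level. The claimed bound changes by a factor $O(M^{O(1)})$. So we may assume that $q\ge3$ and
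$$Z:=\frac{c_0q^\kappa}{2L}\ge1.$$

In Proposition 2.1, every $b=at$ in the region of integration now satisfies (3.1). That region has volume $O((qM)^\epsilon)$. Summing over $\pi$ and applying Proposition 4.1, we obtain
$$\sum_{\pi\in\mathcal A}Z^{2\sigma_{\pi,v}}\dim\pi^{K(q)}\ll M^{O(1)}q^{n(n-1)/2+n(n+1)/2+\epsilon}=M^{O(1)}q^{n^2+\epsilon}.\tag{5.1}$$

It remains to return to classical forms (cf. [AB, §2]). By strong approximation, $[G]/K(q)$ is a disjoint union of $\varphi(q)/2$ copies of $X(q)$. They are indexed through the determinant by $(\mathbb Z/q\mathbb Z)^\times/\{\pm1\}$, and $K$ permutes them transitively.

Place $\varpi\in\mathcal F$ on the identity component and extend it by zero. The result is an eigenfunction of the invariant differential operators. For finite $v$, it is also an eigenfunction of the spherical Hecke operators at $v$ that are supported on matrices with unit determinant. These eigenvalues determine the Satake parameters up to a common factor, and unitarity of the central character then determines their absolute values. Hence the extended form lies in the sum of the spaces $\pi^{K(q)}$ with $\pi\in\mathcal A$ and $\sigma_{\pi,v}=\sigma_{\varpi,v}$.

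This sum is $K$-stable, so it also contains a translate of $\varpi$ on each of the other components. Therefore
$$\frac{\varphi(q)}2\,N_v(\sigma,\mathcal F)\le\sum_{\substack{\pi\in\mathcal A\\ \sigma_{\pi,v}\ge\sigma}}\dim\pi^{K(q)}\ll M^{O(1)}q^{n^2+\epsilon}Z^{-2\sigma}$$
by (5.1). Since $\varphi(q)\gg q^{1-\epsilon}$ and $Z^{-2\sigma}\ll M^{O(1)}q^{-2\kappa\sigma}$, Theorem 1.1 follows. ∎
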